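\documentclass[12pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\pp}{\mathsf p}
\newcommand{\D}{\mathsf D}
\newcommand{\cc}{\mathbf c}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title[Quasi-lisse affine vertex algebras and $\W$-algebras]{Quasi-lisse affine vertex algebras and logarithmic $C_2$-cofinite $\W$-algebras}
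\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the levels at which a simple affine vertex algebra $L_k(\g)$ is quasi-lisse. When $k+h^\vee$ is a positive rational number, this happens exactly when an explicit two-sided cell of an affine Weyl group is finite. For each simply-laced $\g$, we then decide $C_2$-cofiniteness of the simple principal $\W$-algebra at all but finitely many of these levels. This gives infinite families of irrational $C_2$-cofinite vertex operator algebras in types $D$ and $E$. The proofs rest on a deformed Wakimoto realization and on fusion rules for projective modules at positive level.
\end{abstract}

\maketitle

\section{Introduction}

Logarithmic conformal field theory is modelled on vertex operator algebras that are $C_2$-cofinite but irrational. Their general theory has advanced considerably. The modules of a simple self-dual $C_2$-cofinite algebra form a modular category \cite{McR}, and $C_2$-cofiniteness passes to finite orbifolds \cite{Ri}. The classification of modules for the cyclic orbifolds of the triplet algebra, which Adamovi\'c and Milas reduced to fusion rules in \cite{AM}, was completed in \cite{CMY}. Examples have not kept pace. Most of the known ones come from algebras of triplet type or from symplectic fermions.

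A much larger supply is expected from quantum Hamiltonian reduction. The simple affine vertex algebra $L_k=L_k(\g)$ is called \emph{quasi-lisse} if its associated variety consists of nilpotent elements. In that case, reduction at a generic point of the variety gives a $C_2$-cofinite $\W$-algebra \cite{A15}. So one wants to know for which $k$ the algebra $L_k$ is quasi-lisse. This holds at admissible levels \cite{A15}, and at several series of non-admissible levels found by Arakawa and Moreau \cite{AMo1,AMo2}. For simply-laced $\g$ and integer levels, Shan, Yan and Zhao conjectured the answer and related it to cells in affine Weyl groups \cite{SYZ}. Xie and Yan predicted many $C_2$-cofinite $\W$-algebras on physical grounds \cite{XY}. To our knowledge, the non-admissible cases have so far been verified only for particular families or levels. A recent example is the theorem of Adamovi\'c and Vukorepa that the simple principal $\W$-algebra of type $D_4$ at $k+h^\vee=4/7$ is $C_2$-cofinite and irrational \cite{AV}.

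In this paper we answer the question for every simple Lie algebra and every level. As in \cite{AM}, we combine an upper bound coming from fusion rules with a deformed free field realization. No singular vectors are needed. For simply-laced $\g$ and $k+h^\vee=p/q>0$ in lowest terms, the result is that $L_k$ is quasi-lisse exactly for the following numerators:
\begin{equation}\label{list}
\begin{array}{ll}
A_{n-1}: & p\ge n,\\[1pt]
D_n: & p>n,\ \text{ or $p$ is even, $\ \frac{2n+2}{3}\le p\le n\ $ and $\ p\ne n-1$},\\[1pt]
E_6: & p=6,7\ \text{ or }\ p\ge 9,\\[1pt]
E_7: & p=6,8\ \text{ or }\ p\ge 10,\\[1pt]
E_8: & p=6\ \text{ or }\ p\ge 9.
\end{array}
\end{equation}
The admissible levels are those with $p\ge h$, the Coxeter number. Every $p<h$ in this list, together with every $q\ge h$ prime to $p$, gives an irrational $C_2$-cofinite principal $\W$-algebra. The example of \cite{AV} is the case $(D_4;4,7)$.

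In Section 2 we derive the classification (Theorem \ref{main}) from two statements, which are proved in the following two sections. In Section 3 we show that fusion products of projective modules at positive level are projective. This step uses the recent rigidity theorem of McRae \cite{McR} at negative level. In Section 4 we deform the Wakimoto realization, and show that a quotient of the universal affine vertex algebra is quasi-lisse if and only if it has finitely many irreducible ordinary modules. In Section 5 we obtain the list \eqref{list} and the results on $\W$-algebras (Theorem \ref{Walg}). We end with the cases that remain open.

\section{Classification of quasi-lisse affine vertex algebras: A fusion rules approach}

Let $\g$ be a simple complex Lie algebra and $G$ the simply connected group. We write $\mathfrak h$, $\Phi$, $W$, $P$, $P_+$, $\rho$ for the Cartan subalgebra, roots, Weyl group, weight lattice, dominant weights and Weyl vector. Identify $\g$ with $\g^*$ by the invariant form for which long roots have squared length $2$. Fix a level $k$ with
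$$\kappa:=k+h^\vee\ne0 .$$
Let $V^k$ be the universal affine vertex algebra and $L_k$ its simple quotient. For $\lambda\in\mathfrak h^*$, let $M(\lambda)$ and $L(\lambda)$ be the Verma and irreducible $\gh$-modules of level $k$, graded by the Sugawara operator $L_0$. Their lowest conformal weight is $h_\lambda=(\lambda|\lambda+2\rho)/2\kappa$. For $\lambda\in P_+$, let $E_\lambda$ be the irreducible $\g$-module, $\chi_\lambda$ its character, $E_{\lambda^*}$ its dual, and $\Delta(\lambda)$ the Weyl module induced from it. Contragredient modules are denoted by a prime.

Let $V=V^k/I$ with $I$ a proper ideal. The associated variety $X_V\subset\g$ is the zero set of the image of $I$ in $V^k/C_2(V^k)=\C[\g]$. It is a closed $G$-invariant cone, and $V$ is quasi-lisse if $X_V$ lies in the nilpotent cone $\mathcal N$. The following criterion is proved in Section 4.

\begin{theorem}\label{criterion}
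The following are equivalent:
\begin{itemize}
\item[(1)] $V$ is quasi-lisse;
\item[(2)] $L(\lambda)$ is a $V$-module for only finitely many $\lambda\in\mathfrak h^*$;
\item[(3)] $L(\lambda)$ is a $V$-module for only finitely many $\lambda\in P_+$.
\end{itemize}
\end{theorem}

For the rest of this section, $\kappa\in\Q_{>0}$. Let $\KL_k$ be the category of level $k$ modules on which the action of $\g[t]$ integrates to $G[[t]]$. Since $h_\lambda\to+\infty$ on $P_+$, each $L(\lambda)$ with $\lambda\in P_+$ has a projective cover $\PP(\lambda)$ in $\KL_k$. It has a finite Weyl flag, in which $\Delta(\nu)$ occurs $[\Delta(\nu):L(\lambda)]$ times (cf.\ \cite{So}). The elements
$$\pp_\lambda=\sum_{\nu\in P_+}[\Delta(\nu):L(\lambda)]\,\chi_\nu\qquad(\lambda\in P_+)$$
form a basis of $\Z[P]^W$. As $h_\nu>0$ for $\nu\ne0$, we have $\PP(0)=V^k$ and $\pp_0=1$. The next statement is proved in Section 3.

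\begin{theorem}\label{fusion}
Let $\lambda\in P_+$. If $L(\lambda)$ is an $L_k$-module, then $\pp_0$ occurs with nonzero coefficient in $\pp_\lambda\pp_{\lambda^*}$.
\end{theorem}

\subsection{The cell attached to a level}
For $\alpha\in\Phi$, let $n_\alpha$ be the numerator of $2\kappa/(\alpha|\alpha)$. Let $W_\kappa$ be the affine Weyl group generated by the reflections of $\mathfrak h^*_{\mathbb R}$ in the hyperplanes $\langle\mu,\alpha^\vee\rangle\in n_\alpha\Z$. It is the integral Weyl group of the weights in $P$ at level $k$, acting on $\rho$-shifted weights. Its simple reflections are those of $W$ and one more, $s_0$. Let $\mathcal A$ be the closed fundamental alcove.

For $\xi\in P\cap\mathcal A$, let $W_\xi\subset W_\kappa$ be the stabilizer and $w_\xi$ its longest element. Let $W^\xi$ be the set of $y\in W_\kappa$ that are longest in $yW_\xi$. Every $\mu\in P$ is uniquely of the form $y\xi$ with $\xi\in P\cap\mathcal A$ and $y\in W^\xi$. We denote by $\cc(\mu)$ the two-sided cell containing $y$.

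Let $C_y=\sum_xP_{x,y}(1)\,x$ be the Kazhdan--Lusztig basis of $\Q[W_\kappa]$, so that $C_s=1+s$. The preorder $\le_L$ is generated by the relations $y\le_Lz$ whenever $C_y$ occurs in some $C_sC_z$. Thus $W^\xi=\{y: y\le_Lw_\xi\}$. We use the following facts from \cite[Chapters 8, 14, 15, 18]{L03}, \cite{LX} and \cite{L89}.
\begin{itemize}
\item[(C1)] If $y\le_Lz$ lie in the same two-sided cell, then they lie in the same left cell. A left cell and a right cell in the same two-sided cell intersect. The elements of a right cell have the same left descents.
\item[(C2)] Every two-sided cell contains an element $y$ that is shortest in $Wy$.
\item[(C3)] A two-sided cell is finite if one of its left cells is finite.
\item[(C4)] Two-sided cells correspond bijectively to the nilpotent orbits of the Lie algebra with root system $\{n_\alpha\alpha\}$. A cell is finite if and only if its orbit is distinguished. The cell of $w_\xi$ corresponds to the orbit with Springer representation $j_{W_\xi}^W(\mathrm{sgn})$, where $W_\xi$ is identified with its image in $W$.
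\end{itemize}
To see (C3), let $\Gamma$ be a finite left cell and $y$ an element of its two-sided cell. Choose $x\in\Gamma$ in the right cell of $y$. In Lusztig's asymptotic ring we have $t_{x^{-1}}t_y\ne0$. By cyclic symmetry of the structure constants, $t_{y^{-1}}$ occurs in $t_zt_{x^{-1}}$ for some $z\in\Gamma$. This leaves finitely many $y$.

Write $\rho=w\xi_0$ with $\xi_0\in\mathcal A$ and $w\in W^{\xi_0}$. We denote by $\Gamma$ the left cell of $w_{\xi_0}$, by $\cc_\kappa$ its two-sided cell, and by $\OO_\kappa$ the corresponding orbit. By (C4), $\OO_\kappa$ has Springer representation $j_{W(\Phi_\kappa)}^W(\mathrm{sgn})$, where
$$\Phi_\kappa=\{\alpha\in\Phi:\ \langle\rho,\alpha^\vee\rangle\in n_\alpha\Z\}.$$

The group $W_\kappa$ acts on $\Q[P]$ by permuting the basis $e^\mu$. For $\mu=y\xi$ as above, the character formula of Kashiwara and Tanisaki \cite{KT} says that
\begin{equation}\label{KT}
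b_\mu:=\sum_{\nu\in P}[M(\nu-\rho):L(\mu-\rho)]\,e^\nu=|W_\xi|^{-1}\,C_y\,e^\xi .
\end{equation}
The $b_\mu$ form a basis of $\Q[P]$. The next lemma adapts Ostrik's description of tensor ideals by cells \cite{O}.

\begin{lemma}\label{order}
Let $\lambda,\nu\in P_+$ and $\chi\in\Q[P]^W$. If $\pp_\nu$ occurs in $\chi\pp_\lambda$, then $\cc(\nu+\rho)\le\cc(\lambda+\rho)$.
\end{lemma}

\begin{proof}
Put $\Alt=\sum_{u\in W}\mathrm{sgn}(u)u$. For $\nu\in P_+$, Weyl's character formula shows that the coefficient of $e^{\nu+\rho}$ in $\Alt(b_\mu)$ is $[\Delta(\nu):L(\mu-\rho)]$. Therefore
\begin{equation}\label{alt}
\Alt(b_\mu)=\begin{cases}\Alt(e^\rho)\,\pp_{\mu-\rho}&\text{if }\mu-\rho\in P_+,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Let $\mathcal J\subset\Q[W_\kappa]$ be the two-sided ideal spanned by the $C_y$ with $y$ in a cell $\le\cc(\lambda+\rho)$. We have $\mathcal Je^\xi=\mathcal JC_{w_\xi}e^\xi$. So by \eqref{KT}, the space $\mathcal J\cdot\Q[P]$ is spanned by the $b_\mu$ with $\cc(\mu)\le\cc(\lambda+\rho)$. Multiplication by $\chi$ commutes with $W_\kappa$, hence preserves this space. It remains to apply $\Alt$ to $\chi b_{\lambda+\rho}$ and use \eqref{alt}.
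\end{proof}

\begin{lemma}\label{vacuum}
We have $w\in\Gamma$. In particular, $\cc(\rho)=\cc_\kappa$.
\end{lemma}

\begin{proof}
By (C1) and (C2), there is $y\in\Gamma$ that is shortest in $Wy$. Then $y\in W^{\xi_0}$ and $y\xi_0$ is dominant. If a simple reflection $s\in W$ fixed $y\xi_0$, then $sy$ would be a longer element of $yW_{\xi_0}$, which is impossible. Hence $y\xi_0=\nu+\rho$ with $\nu\in P_+$. Since $\pp_\nu=\pp_\nu\pp_0$, Lemma \ref{order} gives $\cc_\kappa\le\cc(\rho)$. On the other hand, $w\le_Lw_{\xi_0}$. The claim follows from (C1).
\end{proof}

\subsection{Twisting and the classification}
Let $\widehat W$ be the Weyl group of $\gh$. It acts on $\mathfrak h^*$ as $W\ltimes\kappa Q^\vee$, where $Q^\vee$ is the coroot lattice, and it contains $W_\kappa$. For $M$ in a block of category $\mathcal O$, write
$$\ch M=\sum_{\nu\in\mathfrak h^*}n_M(\nu)\ch M(\nu-\rho).$$
Viewing $n_M$ as a functional on $\Q[P]$, we have $[M:L(\mu-\rho)]=n_M(b_\mu)$ for $\mu\in P$.

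Let $\alpha$ be a simple root of $\gh$, with Chevalley generators $e_\alpha,f_\alpha$. Let $T_\alpha M$ and $T^1_\alpha M$ be the cokernel and kernel of $M\to M[f_\alpha^{-1}]$, twisted by the automorphism $\exp(\ad e_\alpha)\exp(-\ad f_\alpha)\exp(\ad e_\alpha)$. These are Arkhipov's twisting functor and its derived functor (see \cite{A04}). Both modules lie in $\mathcal O$, and
\begin{equation}\label{twist}
n_{T_\alpha M}-n_{T^1_\alpha M}=n_M\circ s_\alpha .
\end{equation}
Indeed, on restricting to $\alpha$-strings, this becomes the same identity for $\mathfrak{sl}_2$, where it is clear for Verma modules.

The following is an affine version of one half of the Joseph--Vogan description of primitive ideals. Related arguments appear in \cite{A16}.

\begin{lemma}\label{left}
Let $V=V^k/I$. The functors $T_\alpha$ and $T_\alpha^1$ preserve $V$-modules. If $y,z\in W^\xi$, $y\le_Lz$, and $L(y\xi-\rho)$ is a $V$-module, then so is $L(z\xi-\rho)$.
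\end{lemma}

\begin{proof}
The span of the modes $a_{(n)}$, $a\in I$, is stable under $\ad e_\alpha$ and $\ad f_\alpha$. Both act locally nilpotently on it. Indeed, they shift the $\mathfrak h$-weight of $a$ by a root and do not increase its conformal weight. So the twisting automorphism preserves this span. Moreover, $a_{(n)}f_\alpha^{-r}$ is a finite combination of the operators $f_\alpha^{-r-j}(\ad f_\alpha)^j(a_{(n)})$. Hence $I$ annihilates $M[f_\alpha^{-1}]$ whenever it annihilates $M$. This proves the first assertion.

By \eqref{twist}, the group generated by the functions $n_M$, for $V$-modules $M$, is stable under $\widehat W$ and therefore under $W_\kappa$. For the second assertion we may assume that $y\ne z$ and that $C_y$ occurs in $C_sC_z$. Put $L=L(y\xi-\rho)$. By \eqref{KT}, $n_L(s\,b_{z\xi})$ is the coefficient of $C_y$ in $C_sC_z$, which is nonzero. So $n_M(b_{z\xi})\ne0$ for some $V$-module $M$, and $L(z\xi-\rho)$ is a subquotient of $M$.
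\end{proof}

\begin{theorem}\label{main}
Let $\g$ be any simple Lie algebra and $k+h^\vee=\kappa\in\Q_{>0}$. The following are equivalent:
\begin{itemize}
\item[(1)] $L_k$ is quasi-lisse;
\item[(2)] the cell $\cc_\kappa$ is finite;
\item[(3)] the nilpotent orbit $\OO_\kappa$ is distinguished.
\end{itemize}
Whether or not they hold, $L(z\xi_0-\rho)$ is an $L_k$-module for every $z\in\Gamma$.
\end{theorem}

\begin{proof}
Conditions (2) and (3) are equivalent by (C4). Since $L_k=L(w\xi_0-\rho)$ and $w\in\Gamma$, the last assertion follows from Lemma \ref{left}. If $\cc_\kappa$ is infinite, then so is $\Gamma$ by (C3). In that case $L_k$ is not quasi-lisse, by Theorem \ref{criterion}.

Now suppose that $\lambda\in P_+$ and that $L(\lambda)$ is an $L_k$-module. Theorem \ref{fusion} and Lemma \ref{order} give $\cc(\rho)\le\cc(\lambda+\rho)$. Applying Lemma \ref{order} to $\pp_\lambda=\pp_\lambda\pp_0$ gives the reverse inequality. Thus $\lambda+\rho=y\xi$, with $y\in\cc_\kappa$ and $\xi$ in the finite set $P\cap\mathcal A$. If $\cc_\kappa$ is finite, there are finitely many such $\lambda$. Then $L_k$ is quasi-lisse, by Theorem \ref{criterion}.
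\end{proof}

\begin{remark}
The other levels are known. If $\kappa\notin\Q_{\ge0}$, then $V^k$ is simple \cite{GK} and $X_{L_k}=\g$. At the critical level, $X_{L_k}\subset\mathcal N$, because the generators of the Feigin--Frenkel center vanish in $L_k$.
\end{remark}

\section{Fusion rules for projective modules and a proof of Theorem \ref{fusion}}

We keep $\kappa\in\Q_{>0}$, and put $k^*=-k-2h^\vee$, so that $k^*+h^\vee=-\kappa$. The plan is to transport the tensor product from level $k^*$, where it is rigid, to level $k$.

\subsection{Intertwining maps}
In this subsection the level is $k$ or $k^*$. A module $M$ in $\KL$ is the direct sum of the generalized eigenspaces $M_{[r]}$ of $L_0$. We assume that the weights $r$ are bounded below, and put
$$\widehat M=\prod_rM_{[r]},\qquad \g_-=t^{-1}\g[t^{-1}],\qquad \overline M=M/\g_-M .$$
The module $M$ has a finite Weyl flag if and only if it is free of finite rank over $U(\g_-)$. In that case we write $[M]\in\Z[P]^W$ for the character of $\overline M$. For example, $[\PP(\lambda)]=\pp_\lambda$.

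An \emph{intertwining map} of type $\binom{M}{M_1\,M_2}$ is a linear map $\Y:M_1\otimes M_2\to\widehat M$ commuting with $\g\otimes\C[t^{\pm1},(t-1)^{-1}]$. This Lie algebra acts on $M_1$, $M_2$ and $\widehat M$ through expansions at $1$, $0$ and $\infty$. Such maps are the values at $z=1$ of logarithmic intertwining operators \cite{HLZ,Zh}. In particular, the image of $\Y$ is stable under $L_0$. The homogeneous components of the image span a submodule $U(\Y)\subset M$.

Let $\mathfrak a$ be the subalgebra of $\g$-valued functions vanishing at $\infty$, and set
$$\langle M_1,M_2\rangle=(M_1\otimes M_2)/\mathfrak a(M_1\otimes M_2).$$
By partial fractions, $\Delta(\lambda)\otimes\Delta(\mu)$ is a free $U(\mathfrak a)$-module generated by $E_\lambda\otimes E_\mu$. So on modules with Weyl flags, the functor $\langle M_1,M_2\rangle$ is exact in each variable and has $\g$-character $[M_1][M_2]$.

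\begin{lemma}\label{bound}
If $M_1$ and $M_2$ have Weyl flags, then $\Y$ induces a surjection $\langle M_1,M_2\rangle\to\overline{U(\Y)}$.
\end{lemma}

\begin{proof}
Put $U=U(\Y)$. The algebra $\mathfrak a$ acts on $\widehat U$ through $t^{-1}\g[[t^{-1}]]$, so we obtain a map $\langle M_1,M_2\rangle\to\prod_r\overline U_{[r]}$. Its image is finite-dimensional and $L_0$-stable. It therefore contains the homogeneous components of its elements, and equals $\overline U$.
\end{proof}

The finitely generated objects of $\KL_{k^*}$ have finite length. They form a tensor category whose product $\boxtimes$ represents intertwining maps \cite{KL,Zh}. We need two facts about it.
\begin{itemize}
\item[(T1)] If $N_1,N_2$ have Weyl flags, so does $N_1\boxtimes N_2$ \cite[\S28]{KL}.
\item[(T2)] The category is rigid, and the dual of $N$ is $N'$. Kazhdan and Lusztig proved this under restrictions on the level, and McRae proved it in general \cite{McR}.
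\end{itemize}
In particular, $\boxtimes$ is exact. A module $T$ is \emph{tilting} if both $T$ and $T'$ have Weyl flags. Equivalently, $T$ has a Weyl flag and $\Ext^1(N,T)=0$ for every $N$ with a Weyl flag. By (T1) and (T2), products of tilting modules are tilting.

\subsection{Changing the sign of $\kappa$}
Let $\mathcal D$ be the vertex algebra of chiral differential operators on $G$ \cite{AG,Zhu}. It has the following properties.
\begin{itemize}
\item[(D1)] It carries commuting actions of $V^k$ and $V^{k^*}$, given by vertex algebra homomorphisms into $\mathcal D$. The sum of the two operators $L_0$ defines a $\Z_{\ge0}$-grading. The jet algebra $\C[G[[t]]]$ is a commutative vertex subalgebra, and $\mathcal D_0=\C[G]$.
\item[(D2)] For either action of $\gh$, the module $\mathcal D$ is induced from $\C[G[[t]]]$, on which the two copies of $\g[t]$ act by left and right translations. In the resulting decomposition $\mathcal D=U(\g_-)\otimes\C[G[[t]]]$, the other copy of $\g[t]$ acts only on the second factor.
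\end{itemize}
For $N\in\KL_{k^*}$ and $M\in\KL_k$, put
$$\D N=\Hom_{V^{k^*}}(N,\mathcal D),\qquad \D^*M=\Hom_{V^k}(M,\mathcal D).$$
The next lemma is the duality of Arkhipov and Soergel \cite{So}. We include the short proof.

\begin{lemma}\label{duality}
The functors $\D$ and $\D^*$ are mutually inverse exact anti-equivalences between the modules with Weyl flags at levels $k^*$ and $k$. They send $\Delta(\lambda)$ to $\Delta(\lambda^*)$, and they match tilting modules of level $k^*$ with finitely generated projective modules of level $k$.
\end{lemma}

\begin{proof}
By (D2), $\mathcal D$ is injective for each action of $G[[t]]$. So $\Ext^1(\Delta(\lambda),\mathcal D)=0$, and both functors are exact on modules with Weyl flags. Also
$$\D\Delta(\lambda)=U(\g_-)\otimes\Hom_G(E_\lambda,\C[G])=\Delta(\lambda^*),$$
and similarly for $\D^*$. The evaluation maps $N\to\D^*\D N$ and $M\to\D\D^*M$ are isomorphisms for Weyl modules, hence for all modules with Weyl flags.

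It follows that $T$ is tilting if and only if $\Ext^1(\D T,M)=0$ for every $M$ with a Weyl flag. This condition holds if $\D T$ is projective. Conversely, assume it, and choose a surjection onto $\D T$ from a finitely generated projective module. The kernel is a direct summand over $U(\g_-)$, so it has a Weyl flag. The surjection therefore splits.
\end{proof}

\begin{proposition}\label{monoidal}
Let $N_1,N_2\in\KL_{k^*}$ have Weyl flags, and put $N=N_1\boxtimes N_2$. There is an intertwining map $\Y$ of type $\binom{\D N}{\D N_1\ \D N_2}$ through which every intertwining map out of $\D N_1\otimes\D N_2$ factors. Moreover, $[\D N]=[\D N_1][\D N_2]$.
\end{proposition}

\begin{proof}
Let $\mathcal D^{[r]}$ be a generalized eigenspace of the level $k$ operator $L_0$, and let $\mathrm{pr}_r$ be the projection onto it. By (D1), $\mathcal D^{[r]}$ is a module of level $k^*$ whose weights are bounded below. For $f_i\in\D N_i$, the Jacobi identity shows that
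$$n_1\otimes n_2\ \longmapsto\ \mathrm{pr}_r\,Y_{\mathcal D}(f_1(n_1),1)f_2(n_2)$$
is an intertwining map of level $k^*$. By Lemma \ref{bound}, its components span a finitely generated module. So it defines an element
$$\Y_r(f_1\otimes f_2)\in\Hom_{V^{k^*}}(N,\mathcal D^{[r]})=(\D N)_{[r]} .$$
The Jacobi identity for the level $k$ currents shows that $\Y=(\Y_r)_r$ is an intertwining map. It is natural in $N_1$ and $N_2$.

We claim that the induced $\g$-module map
$$\overline\Y:\langle\D N_1,\D N_2\rangle\longrightarrow\overline{\D N}$$
is bijective. Both sides are exact in each $N_i$, so we may take $N_1=\Delta(\lambda)$ and $N_2=\Delta(\mu)$. The source is then $E_\lambda^*\otimes E_\mu^*$. By Lemma \ref{bound},
$$\dim\overline{\D N}=\dim\overline N\le\dim E_\lambda\otimes E_\mu ,$$
so it suffices to prove injectivity.

Suppose that $\overline\Y(f)=0$ with $f=\sum_jf_1^j\otimes f_2^j\in E_\lambda^*\otimes E_\mu^*$. Then each $\Y_r(f)$ lies in $\g_-\D N$, so it maps $N$ into $\bigoplus_{m>0}\mathcal D_m$. Hence, for $n_1\in E_\lambda$ and $n_2\in E_\mu$, the degree zero component of $\sum_jY_{\mathcal D}(f_1^j(n_1),1)f_2^j(n_2)$ vanishes. This component is a sum of products in $\C[G]$, namely the function $g\mapsto f(gn_1\otimes gn_2)$. Evaluating at $g=1$ gives $f=0$. This proves the claim and the formula for $[\D N]$.

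Let $\Y_1$ be any intertwining map out of $\D N_1\otimes\D N_2$, with target $M$, and put $U=U(\Y\oplus\Y_1)\subset\D N\oplus M$. The projection $U\to\D N$ is surjective because $\overline\Y$ is. It splits over $U(\g_-)$ because $\D N$ is free. Lemma \ref{bound} gives $\dim\overline U\le\dim\overline{\D N}$, so its kernel $K$ satisfies $\overline K=0$, that is, $K=0$. Thus $U$ is the graph of a homomorphism $\D N\to M$, which takes $\Y$ to $\Y_1$.
\end{proof}

\begin{theorem}\label{projective}
For $\lambda,\mu\in P_+$, the fusion product $\PP(\lambda)\boxtimes\PP(\mu)$ exists and is projective. It contains $\PP(\nu)$ with multiplicity equal to the coefficient of $\pp_\nu$ in $\pp_\lambda\pp_\mu$.
\end{theorem}

\begin{proof}
Write $\PP(\lambda)=\D T_1$ and $\PP(\mu)=\D T_2$ with $T_i$ tilting. By Proposition \ref{monoidal}, the fusion product is $\D(T_1\boxtimes T_2)$, and its class is $\pp_\lambda\pp_\mu$. It is projective by Lemma \ref{duality}.
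\end{proof}

\begin{proof}[Proof of Theorem \ref{fusion}]
Suppose that $L(\lambda)$ is an $L_k$-module. The symmetries of intertwining operators turn the module map into a nonzero intertwining operator of type $\binom{L_k'}{L(\lambda)\ L(\lambda)'}$. Here $L_k'\cong L_k$ and $L(\lambda)'\cong L(\lambda^*)$. Composing with the projective covers, we get a nonzero homomorphism $\PP(\lambda)\boxtimes\PP(\lambda^*)\to L_k$. By Theorem \ref{projective}, this fusion product contains $\PP(0)$, and so $\pp_0$ occurs in $\pp_\lambda\pp_{\lambda^*}$.
\end{proof}

\begin{remark}
For $\g=\mathfrak{sl}_2$, the tensor category of projective modules was determined by McRae and Yang \cite{MY}.
\end{remark}

\section{Deformed Wakimoto realization and a proof of Theorem \ref{criterion}}

\subsection{The deformed realization}
In this section $\kappa$ is any nonzero complex number. Let $x\in\mathfrak h$ be an element whose centralizer $\mathfrak l$ is a standard Levi subalgebra. Write
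$$\g=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u,\qquad \mathfrak l=\mathfrak z\oplus[\mathfrak l,\mathfrak l],$$
and let $U$ be the unipotent group with Lie algebra $\mathfrak u$. Let $\mathcal M$ be the $\beta\gamma$-system with generators $\beta_i$ of weight $1$ and $\gamma_i$ of weight $0$, where the $\gamma_i$ are coordinates on $U$. Let $M_{\mathfrak z}(1)$ be the Heisenberg vertex algebra of $\mathfrak z$ with the nondegenerate form $\kappa(\cdot|\cdot)$.

The parabolic Wakimoto realization \cite[\S6.3]{F} is a homomorphism from $V^k$ to the tensor product of $\mathcal M$, $M_{\mathfrak z}(1)$, and a universal affine vertex algebra of $[\mathfrak l,\mathfrak l]$ at noncritical levels. Replacing the last factor by its simple quotient $L_{\mathfrak l}$, we obtain
$$\varphi:V^k\longrightarrow\mathcal F:=\mathcal M\otimes M_{\mathfrak z}(1)\otimes L_{\mathfrak l}.$$
The vertex algebra $\mathcal F$ is simple, since its three factors are. On currents $y\in\g$ the map has the form
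\begin{equation}\label{wak}
\varphi(y)=\sum_i:\!A_y^i(\gamma)\beta_i\!:+\sum_iB_y^i(\gamma)\,\partial\gamma_i+\sum_jR_y^j(\gamma)J_j .
\end{equation}
Here $\sum_iA^i_y\partial_i$ is the vector field of $y$ on the big cell $U$ of the partial flag variety. The $J_j$ form a basis of $\mathfrak l$, and $\sum_jR_y^j(u)J_j$ is the $\mathfrak l$-component of $\Ad(u^{-1})y$.

Let $\tau$ be an indeterminate. The shift $J\mapsto J+\tau(x|J)\mathbf 1$, for $J\in\mathfrak z$, defines an automorphism of $\mathcal F[\tau]$ acting only on the Heisenberg factor. Composing it with $\varphi$ gives the deformed realization
\begin{equation}\label{deformed}
\varphi_\tau:V^k\to\mathcal F[\tau],\qquad \varphi_\tau(y)=\varphi(y)+\tau\,r_y(\gamma),
\end{equation}
where $r_y(u)=(\Ad(u)x\,|\,y)$. Such shifts appear in the irregular Wakimoto modules of \cite{FFT}. We study the limit $\tau\to\infty$, in analogy with Losev's localization of enveloping algebras \cite{Lo}.

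For a subspace $S\subset V^k$, let $\lim S\subset\mathcal F$ be the set of all $b_0$ such that some element $b_0+b_1\tau^{-1}+\dots+b_m\tau^{-m}$ lies in $\C[\tau^{\pm1}]\,\varphi_\tau(S)$. Then $\lim V^k$ is a vertex subalgebra of $\mathcal F$. For every ideal $I\subset V^k$, the space $\lim I$ is an ideal of $\lim V^k$.

\begin{lemma}\label{dense}
We have $\lim V^k=\mathcal F$.
\end{lemma}

\begin{proof}
Dividing \eqref{deformed} by $\tau$ shows that $r_y(\gamma)\in\lim V^k$. Since $\ad x$ is invertible on $\mathfrak u$, the map $u\mapsto\Ad(u)x$ is an isomorphism of varieties $U\to x+\mathfrak u$. Hence the $r_y$ with $y\in\mathfrak u^-$ generate $\C[U]$, and all $\gamma_i$ lie in $\lim V^k$.

For $y\in\mathfrak l\oplus\mathfrak u$ the function $r_y$ is constant, so $\varphi(y)\in\lim V^k$. If $y\in\mathfrak u$, the last sum in \eqref{wak} vanishes, and the vector fields of these $y$ trivialize the tangent bundle of $U$. So all $\beta_i$ lie in $\lim V^k$. If $y\in\mathfrak l$, the last sum in \eqref{wak} is the current $y$ itself. So the currents of $\mathfrak l$ lie in $\lim V^k$ as well.
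\end{proof}

\begin{proposition}\label{family}
Let $V=V^k/I$, and assume that $x\in X_V$. Then $\varphi(I)=0$. Consequently, $L(\lambda)$ is a $V$-module for every $\lambda\in\mathfrak z^*$.
\end{proposition}

\begin{proof}
Let $\varepsilon:\mathcal F\to\C$ be the projection onto the weight zero subspace $\C[U]$, followed by evaluation at $1\in U$. It vanishes on $C_2(\mathcal F)$ and is multiplicative for the normally ordered product. So $\varepsilon\circ\varphi_\tau$ factors through a ring homomorphism on $V^k/C_2(V^k)=\C[\g]$. By \eqref{deformed}, this homomorphism sends $y$ to $\tau(x|y)$, so it is evaluation at $\tau x$.

Since $X_V$ is a cone containing $x$, we get $\varepsilon\varphi_\tau(I)=0$. Therefore $\varepsilon(\lim I)=0$, and $\mathbf 1\notin\lim I$. By Lemma \ref{dense}, $\lim I$ is a proper ideal of the simple vertex algebra $\mathcal F$, so it is zero. For $a\in I$, the leading coefficient of the polynomial $\varphi_\tau(a)$ lies in $\lim I$. Hence $\varphi_\tau(a)=0$, and in particular $\varphi(a)=0$.

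It follows that $\mathcal M\otimes M_{\mathfrak z}(1,\lambda)\otimes L_{\mathfrak l}$ is a $V$-module for every Fock module $M_{\mathfrak z}(1,\lambda)$. By \eqref{wak}, the vector $\mathbf 1\otimes e^\lambda\otimes\mathbf 1$ is a highest weight vector of weight $\lambda$. So $L(\lambda)$ is a subquotient of this module.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
The implication (1)$\Rightarrow$(2) is known (cf.\ \cite{AK}), and we recall the argument. The Zhu algebra of $V$ is a quotient $U(\g)/J$, and its associated graded algebra is a quotient of $V/C_2(V)$. If $X_V\subset\mathcal N$, then $\operatorname{gr}J$ contains a power of the augmentation ideal of $\C[\g]^G$. Thus $J$ meets the center of $U(\g)$ in an ideal of finite codimension. So only finitely many central characters occur, and hence only finitely many highest weights.

The implication (2)$\Rightarrow$(3) is trivial. Finally, suppose that $X_V\not\subset\mathcal N$. Being closed and $G$-invariant, $X_V$ contains a nonzero semisimple element $x$. After conjugation, $x\in\mathfrak h$ and its centralizer is a proper standard Levi subalgebra. Then $\mathfrak z^*$ contains a fundamental weight $\varpi$. By Proposition \ref{family}, $L(m\varpi)$ is a $V$-module for every $m\ge0$, so (3) fails. \qed

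\section{$C_2$-cofinite principal $\W$-algebras: the simply-laced case}

In this section $\g$ is simply-laced, with Coxeter number $h$ and exponents $m_i$. We write $\kappa=p/q$ with $p,q$ coprime positive integers. By \cite{A15}, the set
$$\{x\in\g:\ (\ad x)^{2p}=0\}$$
is the closure of a single nilpotent orbit $\OO_p$. These orbits are tabulated there.

\begin{proposition}\label{orbit}
We have $\OO_\kappa=\OO_p$. Consequently, $L_k$ is quasi-lisse if and only if $p$ belongs to the list \eqref{list}.
\end{proposition}

\begin{proof}
Here $\Phi_\kappa$ is the set of roots whose height is divisible by $p$. Choose $p'\ge h$ prime to $p$, and consider the admissible level $k'=p'/p-h$. Then $X_{L_{k'}}=\overline{\OO_p}$ by \cite{A15}.

The integral roots of $k'\Lambda_0$ are the $\alpha+np\delta$. Let $y$ be the element of $t_\rho W_{k'+h}$ that sends the positive integral roots to positive roots. Then $y\cdot k'\Lambda_0$ is an admissible weight, and its finite part $\lambda$ is regular dominant with integral root system $\Phi_\kappa$. The corresponding irreducible module is an $L_{k'}$-module by \cite{A16}. So the associated variety of the maximal ideal of $U(\g)$ attached to $\lambda$ lies in $\overline{\OO_p}$.

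By Joseph's theorem \cite{J}, this variety is the closure of the orbit with Springer representation $j_{W(\Phi_\kappa)}^W(\mathrm{sgn})$, which is $\OO_\kappa$. Its dimension is
$$|\Phi|-|\Phi_\kappa|=|\Phi|-2\sum_i\lfloor m_i/p\rfloor .$$
Comparison with the tables of \cite{A15} shows that $\dim\OO_p$ is the same number. Hence $\OO_\kappa=\OO_p$.

By Theorem \ref{main}, it remains to read off when $\OO_p$ is distinguished. It is regular exactly for $p\ge h$, which settles type $A$. In type $D_n$, an orbit is distinguished when its partition has distinct odd parts. For $p<h$ the partition of $\OO_p$ is as follows:
$$
\begin{array}{lll}
p\text{ odd}: & (p,\,2n-p) & \text{if } p>n,\\
 & (p,\,p,\dots) & \text{if } p\le n,\\[2pt]
p\text{ even}: & (p+1,\,2n-p-1) & \text{if } p\ge n,\\
 & (p+1,\,p-1,\,2n-2p-1,\,1) & \text{if } 2n/3\le p<n,\\
 & (p+1,\,p,\,p,\dots) & \text{if } p<2n/3 .
\end{array}
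$$
In type $E$, the orbit is never distinguished for $p\le5$. For $p\ge6$ it is distinguished with five exceptions. These are $D_5$ in $E_6$ ($p=8$), $A_6$ and $E_6(a_1)$ in $E_7$ ($p=7,9$), and $A_6+A_1$ and $A_7$ in $E_8$ ($p=7,8$).
\end{proof}

Let $\W^k(\g)$ be the principal $\W$-algebra and $\W_k(\g)$ its simple quotient. Let $H$ be the quantized Drinfeld--Sokolov reduction functor, and put
$$d(\lambda)=h_\lambda-(\lambda|\rho)=\frac{|\lambda|^2+2(1-\kappa)(\lambda|\rho)}{2\kappa}.$$
We use the following results.
\begin{itemize}
\item[(H1)] The functor $H$ is exact on $\KL_k$, and $H(V^k)=\W^k(\g)$. The lowest conformal weight of $H(\Delta(\lambda))$ is $d(\lambda)$. If $H(L_k)\ne0$, its associated variety is the intersection of $X_{L_k}$ with the principal Slodowy slice \cite{FKW,A15}.
\item[(H2)] If $q\ge h$, then all weights $\lambda\in P$ are nondegenerate. The functor $H$ is exact on their blocks in $\mathcal O$. It sends $M(\lambda)$ to a Verma module of lowest weight $d(\lambda)$, and $L(\lambda)$ to its irreducible quotient \cite{A04}, \cite[\S8]{A07}. In particular, $H(L_k)=\W_k(\g)$.
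\item[(H3)] The algebra $\W^k(\g)$ is unchanged when $\kappa$ is replaced by $1/\kappa$. This is Feigin--Frenkel duality; see \cite{AFO} for arbitrary levels.
\end{itemize}

\begin{theorem}\label{Walg}
Let $\g$ be simply-laced, $k+h=p/q>0$ in lowest terms, and $m=\min(p,q)$.
\begin{itemize}
\item[(1)] If $m$ belongs to the list \eqref{list}, then $\W_k(\g)$ is $C_2$-cofinite.
\item[(2)] If $m$ is not in the list and $\max(p,q)\ge h$, then $\W_k(\g)$ has infinitely many irreducible modules. In particular, it is not $C_2$-cofinite.
\item[(3)] If $m$ is in the list and $m<h\le\max(p,q)$, then $\W_k(\g)$ is $C_2$-cofinite and irrational.
\end{itemize}
\end{theorem}

\begin{proof}
By (H3), we may assume that $p\le q$. Then $d(\mu)>0$ for all nonzero $\mu\in P_+$, and $d(\mu)\to\infty$ on $P_+$.

(1) The maximal ideal $I\subset V^k$ has an exhaustive increasing filtration whose factors are quotients of Weyl modules $\Delta(\mu)$ with $\mu\ne0$. By (H1), the ideal $H(I)$ has only positive conformal weights. So $H(L_k)$ is a nonzero quotient of $\W^k(\g)$, and it maps onto $\W_k(\g)$. By Proposition \ref{orbit} we have $X_{L_k}\subset\mathcal N$. The principal Slodowy slice meets $\mathcal N$ in one point, so $H(L_k)$ is $C_2$-cofinite. Hence so is $\W_k(\g)$.

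(2) By Proposition \ref{orbit} and Theorem \ref{criterion}, $L(\lambda)$ is an $L_k$-module for infinitely many $\lambda\in P_+$. By (H2), the $H(L(\lambda))$ are irreducible $\W_k(\g)$-modules, and their lowest weights are unbounded.

(3) Here $\g$ is of type $D$ or $E$, and the left cell $\Gamma$ is finite. Since $p<h$, there is a root of height $p$, so $w\ne1$. Also $w$ is shortest in $Ww$, because $w\xi_0=\rho$ is regular dominant. Thus $s_0$ is the only left descent of $w$.

If $\Gamma=\{w\}$, then the cell module would be a character of $W_\kappa$ sending $s_0$ to $1$ and the other simple reflections to $-1$. This is impossible, as all simple reflections are conjugate. So there are $y\in\Gamma\setminus\{w\}$ and a simple reflection $s$ such that $C_y$ occurs in $C_sC_w$. Necessarily $sw>w$, so $s=s_\alpha$ for a simple root $\alpha$ of $\g$.

Put $L=L(y\xi_0-\rho)$. It is an $L_k$-module by Theorem \ref{main}, and $n_L(s\,b_\rho)\ne0$. The module $T^1_\alpha L$ is either $0$ or isomorphic to $L$. Hence, by \eqref{twist}, $L_k$ is a composition factor of $X=T_\alpha L$. By Lemma \ref{left}, $X$ is an $L_k$-module. By \eqref{KT} and \eqref{twist}, its composition factors are indexed by elements $z$ with $y\le_Lz\le_Lw_{\xi_0}$. These lie in $\Gamma$, so $X$ has finite length.

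By construction, $e_\alpha$ acts surjectively on $X$. It does not act surjectively on $L_k$, since the vacuum is not in its image. So $L_k$ is not a quotient of $X$, and $X$ is not semisimple. It therefore has a nonsplit subquotient of length two. This subquotient or its dual in $\mathcal O$ is a highest weight module $X_0$, which is again an $L_k$-module. By (H2), $H(X_0)$ is a highest weight $\W_k(\g)$-module of length two. It is not completely reducible, so $\W_k(\g)$ is irrational.
\end{proof}

\begin{remark}
For $m\ge h$, the algebra $\W_k(\g)$ is rational and $C_2$-cofinite by Arakawa's theorems \cite{A15,A15b}. By Theorem \ref{Walg}, these are the only levels with $\max(p,q)\ge h$ at which both properties hold. The algebras in part (3) are simple, self-dual and of CFT type. By \cite{McR}, their module categories are non-semisimple modular tensor categories.
\end{remark}

\begin{remark}
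For each $\g$, there remain finitely many levels with $p,q<h$. For these we prove only part (1) of Theorem \ref{Walg}, and we do not decide rationality. We also do not determine which nilpotent orbits make up $X_{L_k}$, which is the finer part of the conjecture in \cite{SYZ}. Whenever the conditions of Theorem \ref{main} hold, it follows from \cite{A15} that $\W_k(\g,f)$ is $C_2$-cofinite for every $f$ whose orbit is open in $X_{L_k}$.
\end{remark}

\end{document}
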